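\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sinc}{\operatorname{sinc}}

\title{On the sign of the biharmonic Green's function\\ on regions with corners and rough boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Green's function of a clamped plate is positive when the plate is a disc. The question of which other regions share this property goes back to Boggio and Hadamard. In this paper, we show that, for simply connected plane regions, the answer is governed by quasiconformal distortion: there are absolute constants $1<K_0\le K_1$ such that every $K_0$-quasidisc has a positive Green's function, and every region with a nonnegative Green's function is a $K_1$-quasidisc. No regularity of the boundary is assumed. The same analysis settles Osher's conjecture on oscillations near corners. The Green's function, and the stream function of every nontrivial steady Navier--Stokes flow, change sign arbitrarily close to any cusp, any sufficiently narrow corner however rough, and any corner with half-tangents and opening below $146.3\ldots^\circ$. In contrast, regular polygons with sufficiently many sides have an everywhere positive Green's function.
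\end{abstract}

\noindent\textbf{\textit{Keywords:}} Biharmonic equation, Stokes flow, Green's function, Positivity, Corners, Quasidiscs

\section{Introduction}
The deflection of a clamped plate and the stream function of a plane Stokes flow with no-slip walls both satisfy the biharmonic equation, and both vanish to second order on the boundary. This problem has no maximum principle. A plate pushed in one direction may move in the other, and a slow flow may reverse.

In 1905, Boggio showed that the Green's function of the disc is nevertheless positive~\cite{boggio}, and he and Hadamard expected the same for all convex regions~\cite{hadamard}. Duffin disproved this for the infinite strip~\cite{duffin}. Further counterexamples were found by Garabedian~\cite{garabedian}, Loewner~\cite{loewner}, Szeg\H{o}~\cite{szego}, and Engli\v{s} and Peetre~\cite{ep}, among others. In the opposite direction, positivity holds for certain lima\c{c}ons~\cite{ds}, and for small smooth perturbations of the disc or the ball~\cite{gs,gr}. The weakest smoothness known to us under which it persists is closeness to the disc in $C^{2,\gamma}$, due to Sassone~\cite{sassone}. The subject is surveyed in~\cite{ggs}.

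Corners have been studied by separation of variables. Dean and Montagnon~\cite{dm} found that the exponents in a wedge become complex below an angle of about $146.3^\circ$, and Moffatt~\cite{moffatt} identified the resulting eddies. Osher proved that the Green's function of a right-angled wedge oscillates infinitely often~\cite{osher}. The closest earlier results on the sign near corners are those of Seif~\cite{seif}, Coffman~\cite{coffman}, and Kozlov, Kondrat'ev and Maz'ya~\cite{kkm}. More recently, Rachh and Serkh~\cite{rs} found the same oscillating powers in the solutions of the Stokes integral equation on polygons, and drew attention to Osher's conjecture that the oscillations occur on every region with corners. All of this work depends on the exponents of a wedge. To our knowledge, neither a necessary geometric condition for positivity on general regions, nor a region with corners and a positive Green's function, was previously known.

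In this paper, we determine, up to the values of two constants, which simply connected plane regions have a positive Green's function. If the Green's function is nonnegative, then the region is a $K_1$-quasidisc, where $K_1$ is an absolute constant (Theorem~\ref{thm:nec}). Thus every long channel, narrow neck, cusp or slit forces a change of sign, whatever the shape of its walls. Conversely, there is an absolute constant $K_0>1$ such that every $K_0$-quasidisc has a positive Green's function (Theorem~\ref{thm:suff}). This class contains polygons, and regions with nonrectifiable boundary.

We also obtain local results, which apply to the steady Navier--Stokes equations at any Reynolds number. Every nontrivial stream function takes both signs arbitrarily close to a boundary point at which the region is narrow on a sequence of scales (Theorem~\ref{thm:narrow}). If the walls merely have half-tangents at the point, the same holds in every subsector, for all openings below the sharp value $146.3\ldots^\circ$ (Theorem~\ref{thm:corner}). Osher's conjecture is therefore true for all such corners, and, by Theorem~\ref{thm:suff}, false for some polygons.

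The main new ingredient is a Liouville theorem for channels with arbitrary walls. It rests on two observations: if $u\ge0$, then $\Delta u$ is nonnegative on the walls in a weak sense; and $u+\tau\Delta u$ solves the heat equation. Several other ideas are borrowed. The energy estimates are of the Saint-Venant type (see~\cite{ko}). Blow-up arguments for the sign of the Green's function are due to Grunau and Robert~\cite{gr}. The link between positive solutions and real exponents in a wedge appears in~\cite{kkm}. Deducing the sign of $\Delta u$ from that of $u$ is a familiar step in Liouville theorems on the whole space (see~\cite{wx}).

Section~\ref{sec:prelim} fix notation and recall standard facts. Section~\ref{sec:app} develops the estimates and the Liouville theorem, and Section~\ref{sec:main} contains the main results. Examples are collected in Section~\ref{sec:ex}, and open questions in Section~\ref{sec:concl}. One technical proof is deferred to Appendix~A.

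\section{Preliminaries}\label{sec:prelim}
We identify $\R^2$ with $\C$. Throughout, $\Omega\ne\C$ is a simply connected region, possibly unbounded, $d(x)$ is the distance from $x$ to $\partial\Omega$, and $dA$ is area measure. Unless we indicate otherwise, $C$ and $c$ are positive absolute constants, which may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$.

\subsection{The Green's function}
For a function $u$ on $\Omega$, let
\[
e(u)=|D^2u|^2+d^{-2}|\nabla u|^2+d^{-4}u^2 .
\]
We begin with an inequality of Hardy--Rellich type.

\begin{lem}\label{lem:hardy}
Suppose that $\phi\in C_c^\infty(\Omega)$. Then $\int e(\phi)\,dA\le C\int(\Delta\phi)^2\,dA$.
\end{lem}
\begin{proof}
We have $\int|D^2\phi|^2=\int(\Delta\phi)^2$. Ancona's inequality $\int d^{-2}g^2\le16\int|\nabla g|^2$, valid for $g\in C_c^\infty(\Omega)$~\cite{ancona}, bounds the second term of $e(\phi)$.

For the third term, cover $\Omega$ by discs $B(x_j,d_j/4)$, $d_j=d(x_j)$, such that the discs $B(x_j,d_j/20)$ are disjoint. Let $\xi_j\in\partial\Omega$ be nearest to $x_j$, and let $B_j=B(\xi_j,2d_j)$. Every circle about $\xi_j$ meets the complement of $\Omega$, so Wirtinger's inequality gives $\int_{B_j}\phi^2\le Cd_j^2\int_{B_j}|\nabla\phi|^2$. A point $x\in\Omega$ lies in $B_j$ only if $d_j\ge d(x)/2$, and for boundedly many $j$ with $d_j$ in any dyadic range. Multiplying by $d_j^{-4}$ and summing, we get $\int d^{-4}\phi^2\le C\int d^{-2}|\nabla\phi|^2$.
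\end{proof}

Let $\cH(\Omega)$ be the space of $u\in H^2_{\rm loc}(\Omega)$ with $\int e(u)\,dA<\infty$. The cutoffs~\eqref{eq:cut} below show that $C_c^\infty(\Omega)$ is dense in it. Hence $\|\Delta u\|_{L^2}$ is an equivalent norm, and $\cH(\Omega)=H^2_0(\Omega)$ if $\Omega$ is bounded. The Green's function $G(\cdot,y)\in\cH(\Omega)$ is defined by
\[
\int\Delta G(\cdot,y)\,\Delta\phi\,dA=\phi(y),\qquad \phi\in\cH(\Omega).
\]
By the Sobolev inequality on $B(y,d(y)/2)$, we have $|\phi(y)|\le Cd(y)\|\Delta\phi\|_{L^2}$, and so
\begin{equation}\label{eq:Genergy}
\int e(G(\cdot,y))\,dA\le Cd(y)^2 .
\end{equation}

\subsection{Strip coordinates}
Let $\Sigma=\{\zeta=t+i\eta:|\eta|<\pi/2\}$ and $\delta=\cos\eta$. Suppose that $f$ maps $\Sigma$ conformally onto $\Omega$. Then $\gamma(t)=f(t)$, $t\in\R$, is a hyperbolic geodesic of $\Omega$, and every geodesic arises in this way. We set $\ell(t)=|f'(t)|$. We use $f$ to identify functions and subsets of $\Omega$ with those of $\Sigma$; derivatives with respect to $\zeta$ carry a subscript. The Koebe theorems (see~\cite{pom}) give
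\begin{equation}\label{eq:koebe}
d\asymp\delta|f'|,\qquad |f''/f'|\le C/\delta,\qquad |f'(t+i\eta)|\ge c\,\delta\,\ell(t).
\end{equation}
In particular, $\ell(t)\asymp d(\gamma(t))$, $|\ell'|\le C\ell$, and $d^{-2}dA\asymp\delta^{-2}dt\,d\eta$.

For a smooth function $\phi$, let $[\phi]=d|\nabla\phi|+d^2|D^2\phi|$. By~\eqref{eq:koebe},
\[
[\phi]\le C\big(\delta|\nabla_\zeta\phi|+\delta^2|D^2_\zeta\phi|\big).
\]
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions
\begin{equation}\label{eq:cut}
\chi_k=\chi\Big(\frac1k\log\frac{\cosh t}{\delta}\Big),\qquad k=1,2,\ldots,
\end{equation}
have compact support, equal $1$ on any given compact set for large $k$, and satisfy $[\chi_k]\le C/k$.

With a function $u$ we associate
\begin{equation}\label{eq:wE}
w=\frac{u}{|f'|},\qquad E(s)=\int_{t>s}w^2\delta^{-4}\,dt\,d\eta\asymp\int_{t>s}d^{-4}u^2\,dA .
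\end{equation}

\subsection{M\"obius transformations and quasidiscs}
Suppose that $m$ is a M\"obius transformation with no pole in $\Omega$, and let $u^m(m(x))=|m'(x)|\,u(x)$. The classical formula for the Kelvin transform reads $(\Delta^2u^m)\circ m=|m'|^{-3}\Delta^2u$. Thus $u\mapsto u^m$ preserves biharmonic functions, and is an isometry of $\cH(\Omega)$ onto $\cH(m\Omega)$ for the norm $\|\Delta u\|_{L^2}$. Consequently,
\begin{equation}\label{eq:mob}
G_{m\Omega}(m(x),m(y))=|m'(x)|\,|m'(y)|\,G_\Omega(x,y).
\end{equation}
Replacing $(f,u)$ by $(m\circ f,u^m)$ changes neither $w$ nor $E$.

A $K$-quasidisc is the image of the unit disc under a $K$-quasiconformal homeomorphism of the sphere. A region is $A$-uniform if any two of its points $x,y$ can be joined in it by an arc of length at most $A|x-y|$, each point $z$ of which cuts off a subarc of length at most $A\,d(z)$ containing $x$ or $y$. If $F$ maps the unit disc conformally onto $\Omega$, and $S_F$ is its Schwarzian derivative, we set
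\[
S(\Omega)=\sup_{|z|<1}(1-|z|^2)^2|S_F(z)|,
\]
which does not depend on the choice of $F$. We use two standard facts (see~\cite{ms,gh} for the first and~\cite{lehto} for the second).

\begin{lem}\label{lem:qd}
A simply connected $A$-uniform region $\Omega\ne\C$ is a $K$-quasidisc, with $K$ depending only on $A$. If $\Omega$ is a $K$-quasidisc, then $S(\Omega)\le6(K^2-1)/(K^2+1)$.
\end{lem}

\subsection{Solutions with no-slip walls}
Suppose that $0\le\eps\le1$. We call a smooth real function $u$ on $\{t>a\}$ an \emph{$\eps$-solution on $(a,\infty)$} if $E(a)<\infty$ and
\begin{equation}\label{eq:eps}
\Delta^2u=\sum_{j=0}^3b_j\cdot D^ju,\qquad |D^ib_j|\le\eps\,d^{\,j-i-4},\quad 0\le i,j\le3,
\end{equation}
for some tensor fields $b_j$. The condition $E(a)<\infty$ expresses both the no-slip condition on the walls $\eta=\pm\pi/2$ and the absence of a source at $t=+\infty$. For example, $G(\cdot,f(0))$ is a $0$-solution on $(0,\infty)$.

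The definition is invariant under similarities of the plane, translations in $t$, and multiplication of $u$ by constants. We may therefore always normalize $f(0)=0$ and $f'(0)=1$.

Interior elliptic estimates bound $d^j|D^ju|$ at $x$, for $j\le5$, by $C$ times the mean of $|u|$ over $B(x,c\,d(x))$. Summing over such discs, we get
\begin{equation}\label{eq:int}
\int_{t>s+1/4}\big(e(u)+d^2|D^3u|^2\big)\,dA\le CE(s),\qquad s\ge a .
\end{equation}
The following lemma records the compactness properties used below.

\begin{lem}\label{lem:cpt}
Suppose that $f_j:\Sigma\to\Omega_j$ are normalized conformal maps. Then a subsequence converges locally uniformly to a conformal map $f:\Sigma\to\Omega$, and the Green's functions with pole $0$ converge locally uniformly to that of $\Omega$.

Suppose further that $u_j$ are $\eps_j$-solutions on $(a_j,\infty)$, where $\eps_j\to0$ and $a_j\to a\ge-\infty$, and that $\limsup_jE_j(s)<\infty$ for each $s>a$. Then a subsequence of $w_j$ converges in $C^4_{\rm loc}(\{t>a\})$ to a function $w$. The function $u=|f'|w$ is biharmonic, and $E(s)\le\liminf_jE_j(s)$ for $s>a$.
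\end{lem}
\begin{proof}
The maps $f_j$ form a normal family, and the limit is univalent by Hurwitz's theorem. The statement about $u_j$ follows from the interior estimates and Fatou's lemma. The Green's functions differ from the fundamental solution by biharmonic functions, which are locally bounded by~\eqref{eq:Genergy}. Any limit lies in $\cH(\Omega)$, by Fatou's lemma and~\eqref{eq:koebe}, and satisfies the defining identity for $\phi\in C_c^\infty(\Omega)$. It is therefore the Green's function of $\Omega$.
\end{proof}

\section{Analytical Apparatus}\label{sec:app}
In this section, we show that nonnegative solutions decay at a controlled rate, and that they cannot exist in an infinite channel. The latter statement is Theorem~\ref{thm:liouville}.

\subsection{Energy estimates}
The following lemma shows that little energy is transmitted along the walls.

\begin{lem}\label{lem:cacc}
Suppose that $u$ is an $\eps$-solution on $(0,\infty)$. Then
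\begin{equation}\label{eq:cacc}
E(1)\le C\int_{1/2<t<1}\delta^2e(u)\,dA+C\eps E(0).
\end{equation}
If $\eps=0$, then also
\begin{equation}\label{eq:tight}
\int_{t>1,\ \chi_k=0}w^2\delta^{-4}\,dt\,d\eta\le Ck^{-2}E(0).
\end{equation}
\end{lem}
\begin{proof}
Suppose that $0\le\phi\le1$, that $[\phi]\le C$, and that $\phi=0$ for $t<1/2$. By~\eqref{eq:int}, $\phi u$ and $\phi^2u$ lie in $\cH(\Omega)$. We have
\[
(\Delta(\phi u))^2-\Delta u\,\Delta(\phi^2u)=(2\nabla\phi\cdot\nabla u+u\Delta\phi)^2-2u\Delta u\,|\nabla\phi|^2\le C[\phi]^2e(u).
\]
Approximating $\phi^2u$ by $\chi_k\phi^2u$, and using~\eqref{eq:eps} and~\eqref{eq:int}, we get
\[
\int\Delta u\,\Delta(\phi^2u)\,dA=\int\phi^2u\,\Delta^2u\,dA\le C\eps E(0).
\]
Lemma~\ref{lem:hardy} now gives
\[
\int d^{-4}\phi^2u^2\,dA\le C\int[\phi]^2e(u)\,dA+C\eps E(0).
\]
Let $\psi(t)$ increase from $0$ to $1$ on $[1/2,1]$, so that $[\psi]\le C\delta$. The choice $\phi=\psi$ yields~\eqref{eq:cacc}. The choice $\phi=\psi(1-\chi_k)$ yields~\eqref{eq:tight}, because $\delta\le2e^{-k}$ wherever $\psi'(1-\chi_k)\ne0$.
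\end{proof}

Suppose now that $J$ is an open interval with closure in $(-\pi/2,\pi/2)$, and that $J'$ is its middle half. We set
\[
N(s)=\int_{s-1}^{s+1}\int_{J'}|w|\,d\eta\,dt .
\]
In the following lemma, we bound the energy in terms of $N$.

\begin{lem}\label{lem:prop}
Suppose that $\kappa>0$. There exist $M$ and $\eps>0$, depending only on $\kappa$ and $J$, such that every $\eps$-solution on $(s-1,\infty)$ satisfies
\[
E(s+1)\le\kappa E(s-1)+MN(s)^2 .
\]
\end{lem}
\begin{proof}
If not, there are normalized $\eps_j$-solutions with $s=0$, $\eps_j\to0$, $E_j(-1)=1$, $N_j(0)\to0$ and $E_j(1)>\kappa$. The limit given by Lemma~\ref{lem:cpt} is biharmonic and vanishes on an open set, so it vanishes on $\{t>-1\}$. Thus $e(u_j)\to0$ locally uniformly, while $\int_{t>1/2}e(u_j)\,dA\le C$. Since $\delta^2$ is small near the walls, the right-hand side of~\eqref{eq:cacc} tends to zero. This contradicts $E_j(1)>\kappa$.
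\end{proof}

\subsection{Nonnegative solutions}
The following lemma is a substitute for Harnack's inequality.

\begin{lem}\label{lem:growth}
There exist $K\ge1$, $M$ and $\eps>0$, depending only on $J$, such that the following holds. Suppose that $u$ is an $\eps$-solution on $(a,\infty)$, that $u\ge0$ on $(a,b)\times J$, where $a+6<b\le\infty$, and that $N(a+3)>0$. Let
\begin{equation}\label{eq:astar}
a_*=a+6+\log^+\big(E(a)/N(a+3)^2\big).
\end{equation}
Then
\begin{align}
N(s)&\le e^{K(1+|s-t|)}N(t), && a+3\le s,t\le b-3,\label{eq:harnack}\\
E(t)&\le MN(t)^2, && a_*\le t\le b-3 .\label{eq:EN}
\end{align}
\end{lem}
\begin{proof}
Consider a disc $B(x_0,\rho)$, with $\rho\le d(x_0)/2$, on which $u\ge0$. Rescale it to the unit disc, and let $L^*$ be the adjoint of the operator in~\eqref{eq:eps}. For $\phi=(1-|x|^2)^k$ we have
\[
L^*\phi=(1-|x|^2)^{k-4}\big(16k^4|x|^4+O(k^3)\big).
\]
Fix $k$ so large that $L^*\phi\ge(1-|x|^2)^{k-4}$ for $|x|\ge1/8$. Since $\int uL^*\phi=0$ and $u\ge0$, it follows that $\int_{B_{1/2}}u\le C\int_{B_{1/8}}u$. By~\eqref{eq:koebe}, chains of such discs show that $N(s)\le e^KN(t)$ whenever $|s-t|\le1$. This implies~\eqref{eq:harnack}.

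Now let $\kappa=e^{-8K}$, and let $j$ be the largest integer with $t+1-2j\ge a+3$. Applying Lemma~\ref{lem:prop} at $s=t-1,t-3,\ldots,t+1-2j$, we get
\[
E(t)\le\kappa^jE(a)+M\sum_{i=0}^{j-1}\kappa^iN(t-1-2i)^2\le e^{-4K(t-a-4)}E(a)+M'N(t)^2 ,
\]
where $M'$ depends only on $J$. By~\eqref{eq:harnack}, $N(t)^2\ge e^{-2K(t-a-2)}N(a+3)^2$. Hence the first term on the right is at most $N(t)^2$ when $t\ge a_*$.
\end{proof}

\subsection{A Liouville theorem}
On a smooth wall, a nonnegative function that vanishes to second order has a nonnegative Laplacian. The following lemma is a form of this fact that holds for arbitrary walls.

\begin{lem}\label{lem:wall}
Suppose that $u\ge0$ is biharmonic in $\Omega$, and that $E(s)<\infty$ for all $s$. Then
\[
\Delta u(t+i\eta)\ge-C\,\delta\,E(t-2)^{1/2}/\ell(t).
\]
\end{lem}
\begin{proof}
See Appendix A.
\end{proof}

We can now prove the Liouville theorem.

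\begin{thm}\label{thm:liouville}
Suppose that $\inf_{t\in\R}\ell(t)>0$. Suppose further that $u\ge0$ is biharmonic in $\Omega$, and that $E(t)\le Me^{M|t|}$ for some $M>0$ and all $t$. Then $u\equiv0$.
\end{thm}
\begin{proof}
In this proof, constants may depend on $u$ and $f$. Let $\omega=\Delta u$, which is harmonic.

\emph{Step 1: $\omega\ge0$.} For $\tau\ge0$, the function $z=u+\tau\omega$ satisfies $\partial_\tau z=\Delta z$, that is, $|f'|^2\partial_\tau z=\Delta_\zeta z$. By Lemma~\ref{lem:wall}, $z\ge-C\tau e^{M|t|}\delta$. Let
\[
\Psi=e^{\Lambda\tau}\cosh(\lambda t)\,\delta^{1/2},\qquad\lambda=M+1 .
\]
Since $|f'|\ge c\delta$, we have
\[
|f'|^2\partial_\tau\Psi-\Delta_\zeta\Psi\ge\Big(c\Lambda\delta^2+\frac1{4\delta^2}-\lambda^2\Big)\Psi>0
\]
for large $\Lambda$. Fix $\kappa>0$ and $T>0$. The function $z+\kappa\Psi$ is positive at $\tau=0$. For $0\le\tau\le T$, it is also positive outside a fixed compact subset of $\Sigma$. It is a strict supersolution, so it cannot attain a negative minimum on $\Sigma\times[0,T]$. Letting $\kappa\to0$, we find that $u+\tau\omega\ge0$ for every $\tau\ge0$. Hence $\omega\ge0$.

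\emph{Step 2: $\omega\equiv0$.} Otherwise $\omega>0$, and Harnack's inequality, transferred from the disc to $\Sigma$, gives
\begin{equation}\label{eq:lower}
\omega\ge c\,e^{-|t|}\delta .
\end{equation}
Let $\psi(t)$ increase from $0$ to $1$ on $[0,1]$. For $T>2$, let $g_T=\psi(t)\,e^{T-|t-T|}\delta$. The kink at $t=T$ contributes a negative measure to the Laplacian, so
\[
\Delta_\zeta g_T\le(\psi''+2\psi')e^t\delta
\]
as distributions. By~\eqref{eq:lower}, $g_T+d|\nabla g_T|\le C_T\,\omega$. Since $u\ge0$, integration by parts gives
\[
\int\chi_kg_T\,\omega\,dA\le C\int_{0<t<1}u\,\delta\,dt\,d\eta+C_T\int_{t>0,\ \chi_k\ne1}d^{-2}u\,\omega\,dA .
\]
By~\eqref{eq:int}, the function $d^{-2}u\omega$ is integrable on $\{t>0\}$. Hence the second term on the right tends to zero as $k\to\infty$. The first term is finite, by~\eqref{eq:lower}, and does not depend on $T$. Letting $k\to\infty$ and then $T\to\infty$, we get $\int_{t>1}e^t\delta\,\omega\,dA<\infty$. By~\eqref{eq:lower} and~\eqref{eq:koebe}, this implies $\int_1^\infty\ell^2\,dt<\infty$, which is impossible.

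\emph{Step 3: $u\equiv0$.} Since $u$ is harmonic, $g=\partial_{x_1}u-i\partial_{x_2}u$ is holomorphic. By~\eqref{eq:int},
\[
\int_{t>s}|g|^2\delta^{-2}\,dt\,d\eta\le CE(s-1).
\]
Therefore the function $I(\eta)=\int_\R|g\,e^{-\zeta^2}|^2\,dt$ is finite and convex, and $\int I\delta^{-2}\,d\eta<\infty$. Its lower limit at both endpoints is thus zero, so $I\equiv0$ and $u$ is constant. Finally, $f$ has a finite normal limit at almost every point of the walls. Hence $\{t>0\}$ contains discs $B(x,c\,d(x))$ with $d(x)$ arbitrarily small, and $\int_{t>0}d^{-4}\,dA=\infty$. Since $E(0)<\infty$, the constant is zero.
\end{proof}

\section{Analysis of the Green's function}\label{sec:main}
In Section~\ref{sec:chan}, we show that a solution can keep its sign along a geodesic only if the region narrows rapidly toward one end of it. We deduce the necessary condition for positivity in Section~\ref{sec:nec}, and prove the sufficient condition in Section~\ref{sec:suff}. Corners are treated in Section~\ref{sec:corner}.

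\subsection{Nonnegative solutions along a geodesic}\label{sec:chan}
Here and in Section~\ref{sec:nec}, we take $J=(-1,1)$. We note that $\int_s^t\ell$ is the length of $\gamma([s,t])$.

\begin{thm}\label{thm:channel}
There exist absolute constants $\eps_0>0$, $R\ge2$ and $C$ such that the following holds. Suppose that $u$ is an $\eps_0$-solution on $(a,\infty)$, that $N(a+3)>0$, and that $u\ge0$ on $\{a<t<b,\ \delta>1/R\}$, where $b\le\infty$. Let $a_*$ be given by~\eqref{eq:astar}. Then
\begin{equation}\label{eq:cigar}
\min\Big(\int_{a_*}^t\ell,\ \int_t^b\ell\Big)\le C\,d(\gamma(t)),\qquad a_*<t<b .
\end{equation}
\end{thm}
\begin{proof}
We claim that $\eps_0$, $R$ and an absolute constant $L$ can be chosen so that, for each $t\in[a_*+L,b-L]$, there is an $s$ with $|s-t|\le L$ and $\ell(s)\le\ell(t)/2$.

If not, there are counterexamples with $\eps_0=1/j$ and $R=L=j$, for all large $j$. We normalize them so that $t=0$, $f_j(0)=0$, $f_j'(0)=1$ and $N_j(0)=1$. By Lemma~\ref{lem:growth}, $E_j(s)\le Ce^{2K|s|}$ for $|s|\le j-3$. Lemma~\ref{lem:cpt} then produces a biharmonic function $u\ge0$ on all of $\Sigma$, with $N(0)=1$, $E(s)\le Ce^{2K|s|}$ and $\ell\ge1/2$. This contradicts Theorem~\ref{thm:liouville}.

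Starting from $s_0=t$, the claim yields points $s_j$ with $|s_{j+1}-s_j|\le L$ and $\ell(s_j)\le2^{-j}\ell(t)$. Either the sequence ends within distance $L$ of $a_*$ or $b$, or it is infinite. In the latter case $\ell(s_j)\to0$, so $b=\infty$ and $s_j\to\infty$. In all cases, the intervals $[s_j-L,s_j+L]$ cover $(a_*,t)$ or $(t,b)$. Since $|\ell'|\le C\ell$, the integral of $\ell$ over their union is at most $C\sum_j2^{-j}\ell(t)$.
\end{proof}

\subsection{A necessary condition for positivity}\label{sec:nec}
The following lemma requires positivity for only one pole.

\begin{lem}\label{lem:onepole}
Suppose that $G(\cdot,y)\ge0$ in $\Omega$ for some $y\in\Omega$. Suppose further that $z$ lies on the hyperbolic geodesic from $y$ to a point $x\in\Omega$. Then the shorter of the two arcs into which $z$ divides the geodesic has length at most $C\,d(z)$.
\end{lem}
\begin{proof}
Choose $f$ with $f(0)=y$ and $f(b)=x$, $b\ge0$, and normalize it. The function $u=G(\cdot,y)$ is a $0$-solution on $(0,\infty)$, and $E(0)\le C$ by~\eqref{eq:Genergy}. Moreover, $N(3)\ge c$. Indeed, otherwise Lemma~\ref{lem:cpt} would produce a Green's function vanishing on an open set, which is impossible by analyticity. Hence $a_*\le C$. The result follows from~\eqref{eq:cigar}, since $|\ell'|\le C\ell$ allows us to replace $a_*$ by $0$.
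\end{proof}

Combining this lemma with M\"obius invariance, we obtain the first half of our main result.

\begin{thm}\label{thm:nec}
There is an absolute constant $K_1$ such that the following holds. Suppose that $\Omega\ne\C$ is simply connected, and that $G(x,y)\ge0$ for all $x,y\in\Omega$. Then $\Omega$ is a $K_1$-quasidisc.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:qd}, it suffices to show that $\Omega$ is $C$-uniform. Let $x,y\in\Omega$ and $\rho=|x-y|$. If $\rho<d(x)/2$, we join the two points by a segment.

Otherwise we use the geodesic, and by Lemma~\ref{lem:onepole} we need only bound its length. Choose $\xi\in\partial\Omega$ with $|\xi-x|\le2\rho$, so that $|\xi-y|\le3\rho$. Let $m(z)=1/(z-\xi)$. The region $m\Omega$ is simply connected and omits $0$. By~\eqref{eq:mob}, its Green's function is nonnegative.

Suppose that $z$ lies on the geodesic and that $|z-\xi|\ge6\rho$. Then $m(z)$ is at distance at least $1/(6\rho)$ from both $m(x)$ and $m(y)$, and at distance at most $1/|z-\xi|$ from the boundary of $m\Omega$. Lemma~\ref{lem:onepole}, applied in $m\Omega$, gives $|z-\xi|\le C\rho$. Hence $d\le C\rho$ along the entire geodesic. Applying Lemma~\ref{lem:onepole} in $\Omega$, at the point that bisects the length of the geodesic, we conclude that this length is at most $C\rho$.
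\end{proof}

\subsection{A sufficient condition for positivity}\label{sec:suff}
We first consider the model $f(\zeta)=e^{-\zeta}$, for which $\Omega$ is the half-plane $x_1>0$. The solution $u=x_1^2$ corresponds to $w=W$, where $W=e^{-t}\delta^2$. We write
\[
\|w\|=E(0)^{1/2},\qquad T_sw(\zeta)=e^sw(\zeta+s),
\]
so that $T_sW=W$.

Suppose that $u$ is a $0$-solution on $(0,\infty)$ in this model. By~\eqref{eq:int}, $u$ belongs to $H^2$ of a half-disc about the origin, and has zero Cauchy data on $x_1=0$. By boundary regularity,
\[
u=A\,x_1^2+O\big(\|w\|\,x_1^2|x|\big),\qquad |x|\le1/e,
\]
where $A=A(w)$ is linear in $w$. Hence there is an absolute constant $C_0$ such that, for all real $s\ge1$,
\begin{equation}\label{eq:model}
|A|\le C_0\|w\|,\qquad|e^sw(s)-A|\le C_0\|w\|,\qquad\|T_sw-AW\|\le C_0e^{-s}\|w\| .
\end{equation}
We fix $\mu=1/(4C_0)$, and $\tau\ge1$ with $C_0e^{-\tau}\le1/4$.

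Suppose now that $f_j\to f$ as in Lemma~\ref{lem:cpt}, and that $S(\Omega_j)\to0$. Then $S(\Omega)=0$, so $f(\zeta)=m(e^{-\zeta})$ for a M\"obius transformation $m$. Since $w$ is M\"obius invariant, limits of $0$-solutions may be regarded as solutions in the model. The following lemma shows that closeness to $W$ propagates along a geodesic.

\begin{lem}\label{lem:step}
There is an absolute constant $\eps_1>0$ such that the following holds. Suppose that $S(\Omega)\le\eps_1$, that $u$ is a $0$-solution on $(0,\infty)$, and that $\|w-W\|\le\mu$. Then $w(s)>0$ for $1\le s\le\tau+1$, and $\|A^{-1}T_\tau w-W\|\le\mu$ for some $A>0$.
\end{lem}
\begin{proof}
Consider a sequence of normalized counterexamples with $S(\Omega_j)\to0$. By Lemma~\ref{lem:cpt}, we may assume that $w_j$ converges locally uniformly to a solution $w$ in the model. By Fatou's lemma, $\|w-W\|\le\mu$. By~\eqref{eq:tight}, $\|T_\tau w_j-T_\tau w\|\to0$.

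Applying~\eqref{eq:model} to $w-W$, we find that $A=A(w)\ge3/4$, that $e^sw(s)\ge1/2$ for $s\ge1$, and that $\|A^{-1}T_\tau w-W\|\le\mu/3$. Both conclusions therefore hold for large $j$, a contradiction.
\end{proof}

The following theorem is the second half of our main result.

\begin{thm}\label{thm:suff}
There is an absolute constant $\eps_2>0$ such that, if $S(\Omega)\le\eps_2$, then $G(x,y)>0$ for all $x,y\in\Omega$. In particular, there is an absolute constant $K_0>1$ such that every $K_0$-quasidisc in $\C$ has a positive Green's function.
\end{thm}
\begin{proof}
Choose $f$ with $f(0)=y$ and $x\in f([0,\infty))$. Let $w$ correspond to $u=G(\cdot,y)/\ell(0)$. By~\eqref{eq:mob}, $w$ is M\"obius invariant. We must show that $w>0$ on $[0,\infty)$.

In the model we have $y=1$, and Boggio's formula reads
\[
16\pi\,G(x,1)=P\log(P/Q)+Q-P,\qquad P=|x-1|^2,\quad Q=|x+1|^2 .
\]
This function is positive, and $A(w)=1/(2\pi)$. By~\eqref{eq:model}, we can fix $s_0\ge1$ such that $\|2\pi T_{s_0}w-W\|\le\mu/2$ in the model.

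By Lemma~\ref{lem:cpt},~\eqref{eq:Genergy} and~\eqref{eq:tight}, there is an $\eps_2\in(0,\eps_1]$ such that $S(\Omega)\le\eps_2$ implies
\[
w>0\ \text{ on }[0,s_0+1],\qquad\|2\pi T_{s_0}w-W\|\le\mu .
\]
We now apply Lemma~\ref{lem:step} repeatedly, to the maps $f(\cdot+s_0+j\tau)$, $j=0,1,2,\ldots$. This shows that $w>0$ on $[s_0+1,\infty)$. The last statement follows from Lemma~\ref{lem:qd}.
\end{proof}

\subsection{Oscillations near corners}\label{sec:corner}
In this section, $\Omega$ is a bounded Jordan region, $p\in\partial\Omega$, and $B$ is a disc centered at $p$. We consider the equation
\begin{equation}\label{eq:ns}
\Delta^2u=c_1\nabla^\perp u\cdot\nabla\Delta u+c_2\Delta u+c_3u\quad\text{in }\Omega\cap B,
\end{equation}
with arbitrary real constants $c_1,c_2,c_3$. It includes the steady Navier--Stokes equations in stream function form, the modified biharmonic equation, and the vibration and buckling problems for a plate.

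By a \emph{nontrivial no-slip solution near $p$}, we mean a weak solution of~\eqref{eq:ns} that does not vanish identically near $p$, and for which $\phi u\in H^2_0(\Omega)$ for all $\phi\in C_c^\infty(B)$. An example is the Green's function, with any pole, of any connected bounded open set that coincides with $\Omega$ near $p$.

We choose $f$ with $f(+\infty)=p$. By Carath\'eodory's theorem, the sets $\{t>a\}$ form a basis of neighborhoods of $p$ in $\Omega$.

\begin{lem}\label{lem:ns}
Suppose that $u$ is a nontrivial no-slip solution near $p$, and that $0<\eps\le1$. Then, for all large $a$, $u$ is an $\eps$-solution on $(a,\infty)$, and $N(a+3)>0$ for every $J$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:hardy}, $e(u)$ is integrable near $p$, so $E(a)<\infty$ for large $a$. Given $x$ near $p$, let $U(\xi)=u(x+d(x)\xi)$. This function satisfies~\eqref{eq:ns} with coefficients $c_1$, $c_2d(x)^2$ and $c_3d(x)^4$, and $\|U\|_{H^2(B_{1/2})}\to0$ as $x\to p$. The nonlinear term is a sum of second derivatives of products of first derivatives of $U$. The usual bootstrap therefore gives $\|U\|_{C^4(B_{1/4})}\to0$. Regarding $c_1\nabla^\perp u$ as a coefficient, we obtain~\eqref{eq:eps}. Finally, $u$ is real analytic, so it vanishes on no open subset of $\{t>a\}$.
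\end{proof}

The following theorem assumes nothing about the regularity of the walls.

\begin{thm}\label{thm:narrow}
There is an absolute constant $c_0>0$ such that the following holds. Suppose that
\[
\liminf_{r\to0}\ \frac1r\,\sup\{d(x):x\in\Omega,\ |x-p|=r\}<c_0 .
\]
Then every nontrivial no-slip solution near $p$ takes both signs in every neighborhood of $p$. Moreover, it does so within the set $\{\delta>1/R\}$, where $R$ is the constant of Theorem~\ref{thm:channel}.
\end{thm}
\begin{proof}
Suppose that $u$ has one sign on $\{t>a,\ \delta>1/R\}$ for some $a$. After increasing $a$, we may apply Theorem~\ref{thm:channel} to $\pm u$, with $b=\infty$. As $t\to\infty$, $d(\gamma(t))\to0$, while the first integral in~\eqref{eq:cigar} increases. Hence, for large $t$,
\[
|\gamma(t)-p|\le\int_t^\infty\ell\le C\,d(\gamma(t)).
\]
Since $\gamma$ meets every small circle about $p$, this contradicts the hypothesis when $c_0=1/C$.
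\end{proof}

The hypothesis holds at every outward cusp, and whenever $\Omega$ lies, near $p$, in a wedge of sufficiently small opening.

We now determine the sharp opening when the walls have half-tangents. Let $\sinc x=\sin x/x$, and let $\lambda_1=4.4934\ldots$ be the first positive root of $\tan x=x$. The function $\sinc$ decreases on $[0,\lambda_1]$, and $|\sinc x|\le|\cos\lambda_1|$ for $x\ge\pi$. We define $\alpha_*\in(0,\pi)$ by
\[
\sinc\alpha_*=|\cos\lambda_1|,\qquad\alpha_*=146.3\ldots^\circ .
\]

\begin{thm}\label{thm:corner}
Suppose that the two arcs of $\partial\Omega$ issuing from $p$ have half-tangents at $p$, and that the interior angle between them is $\alpha\in(0,\alpha_*)$. Suppose further that $u$ is a nontrivial no-slip solution near $p$. Then $u$ takes both signs arbitrarily close to $p$ in every open subsector of the angle. Consequently, $u$ changes sign infinitely often along each ray from $p$ into the angle, except for a set of directions of the first category.
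\end{thm}
\begin{proof}
Let $p=0$, and let the positive real axis bisect the angle. By Lindel\"of's theorem~\cite[Section~3.4]{pom}, $\arg f(\zeta)+\alpha\eta/\pi\to0$ as $t\to\infty$, uniformly in $\eta$. Hence $f(s+\zeta)/f(s)$ converges locally uniformly, as $s\to\infty$, to $f_\infty(\zeta)=e^{-\alpha\zeta/\pi}$. This function maps $\Sigma$ onto the wedge $|\theta|<\alpha/2$.

Suppose that $u$ has one sign near $0$ in some subsector. After a change of sign, $w\ge0$ on $(a,\infty)\times J$ for some $a$ and $J$. Let $M$ be the constant in~\eqref{eq:EN}. Let $\cK$ be the set of functions $v$ on $\Sigma$ such that $|f_\infty'|v$ is biharmonic in the wedge, and
\[
v\ge0\ \text{ on }\R\times J,\qquad N(0)=1,\qquad E(s)\le MN(s)^2\ \text{ for all }s,
\]
where $N$ and $E$ are formed from $v$.

By Lemmas~\ref{lem:ns},~\ref{lem:growth} and~\ref{lem:cpt}, the functions $w(s+\cdot)/N(s)$ have a limit point in $\cK$ as $s\to\infty$. The set $\cK$ is convex, since $E(s)^{1/2}$ is a seminorm and $N(s)$ is linear on it. By~\eqref{eq:harnack} and Lemma~\ref{lem:cpt}, it is compact for locally uniform convergence. The wedge is invariant under dilations, so $v\mapsto v(\cdot+1)/N(1)$ maps $\cK$ continuously into itself.

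By the Schauder--Tychonoff theorem, there are $v\in\cK$ and $\sigma\in\R$ with $v(\cdot+1)=e^{-\sigma}v$. The function $\int_0^1e^{\sigma s}v(\cdot+s)\,ds$ is then nonzero and of the form $e^{-\sigma t}V(\eta)$. Its energy $E(0)$ is finite, so $\sigma>0$ and $\int V^2\delta^{-4}\,d\eta<\infty$. We have thus found a nonzero biharmonic function $r^{1+z}U(\theta)$, with $z=\sigma\pi/\alpha$ real and positive, such that
\[
\big(\partial_\theta^2+(z+1)^2\big)\big(\partial_\theta^2+(z-1)^2\big)U=0,\qquad U=U'=0\ \text{ at }\theta=\pm\alpha/2 .
\]
If $z\ne1$, separating the even and odd parts of $U$ gives $\sin z\alpha=\pm z\sin\alpha$, that is, $|\sinc z\alpha|=\sinc\alpha$. Since $\sinc\alpha>|\cos\lambda_1|$, this forces $z\alpha=\alpha$, a contradiction. If $z=1$, the conditions are $\sin\alpha=0$ or $\sin\alpha=\alpha\cos\alpha$, and neither holds for $0<\alpha<\pi$. This proves the first statement.

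For the second, fix a compact interval of directions in $(-\alpha/2,\alpha/2)$. For each large integer $j$, the directions $\theta$ in this interval for which $u(re^{i\theta})\ge0$ on $0<r<1/j$ form a closed set. It has empty interior by the first statement. The same is true for $-u$, and the result follows.
\end{proof}

\begin{rem}
The value $\alpha_*$ is sharp, by the classical solutions of~\cite{dm,moffatt}. Suppose that $\alpha_*\le\alpha<\pi$, and choose $z$ with $z\alpha\in(\pi,\lambda_1]$ and $\sinc z\alpha=-\sinc\alpha$. Let $g(\theta)=\cos((z+1)\theta)/\cos((z-1)\theta)$. Then $g'(\theta)$ has the sign of $-\theta(\sinc2\theta+\sinc2z\theta)$, so $g$ decreases on $(0,\alpha/2)$, and $g'(\alpha/2)=0$. Hence
\[
r^{1+z}\cos((z-1)\theta)\,\big(g(\theta)-g(\alpha/2)\big)
\]
is a positive biharmonic function in the wedge that satisfies the no-slip condition.
\end{rem}

\section{Examples}\label{sec:ex}
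\subsection{Regions with a positive Green's function}
If $(1-|z|^2)|F''/F'|\le\beta\le1$ on the unit disc, then $F$ is univalent by Becker's criterion~\cite{pom}, and the Cauchy estimates show that its image satisfies $S(\Omega)\le C\beta$. For the regular polygon with $n$ sides,
\[
F'(z)=(1-z^n)^{-2/n},\qquad(1-|z|^2)\Big|\frac{F''}{F'}\Big|\le\frac{2(1-|z|^2)|z|^{n-1}}{1-|z|^n}\le\frac4n .
\]
By Theorem~\ref{thm:suff}, its Green's function is positive everywhere when $n$ is large.

The theorem also applies, for small $\beta>0$, to the image of the disc under any $(1+\beta)$-bi-Lipschitz map of the plane. Likewise, it applies to the region defined by $F'(z)=\exp(\beta\sum_kz^{2^k})$, whose boundary is not rectifiable.

\subsection{Regions on which the sign changes}
Suppose that $\Omega$ is bounded, and that $y$ is the center of a largest inscribed disc. If $G(\cdot,y)\ge0$, then Lemma~\ref{lem:onepole} shows that every geodesic from $y$ has length at most $C\,d(y)$. Thus the Green's function changes sign on \emph{every} simply connected region whose diameter exceeds an absolute multiple of its inradius. This extends the examples of Duffin and Garabedian to arbitrary shapes. By Theorem~\ref{thm:nec}, it also changes sign on every simply connected region with a slit or an inward cusp, since such a region is not a quasidisc.

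Finally, suppose that $d$ is bounded, and that $\gamma(t)\to\infty$ as $t\to\infty$. This describes a semi-infinite channel of bounded width, with arbitrary walls. Both integrals in~\eqref{eq:cigar}, with $b=\infty$, are then unbounded. Hence the stream function of every nontrivial Stokes flow with $E(a)<\infty$ takes both signs arbitrarily far down the channel.

\section{Conclusions and extensions}\label{sec:concl}
We have shown that the simply connected regions with a positive biharmonic Green's function include all quasidiscs of small distortion, and are themselves quasidiscs of bounded distortion. We have also shown that narrow or sharp corners force oscillation without any smoothness of the walls. Several questions remain open.

\subsection{The constants}
The constants $K_0$, $K_1$ and $c_0$ are obtained by compactness, and our proofs do not give their values. Theorem~\ref{thm:corner} shows that a regular polygon with a positive Green's function has at least eleven sides. We do not know whether eleven suffice.

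\subsection{Regions with holes, and higher dimensions}
Theorems~\ref{thm:nec} and~\ref{thm:suff} concern simply connected plane regions. The Green's function of an annulus changes sign~\cite{ep}, and it is natural to ask whether any region with a hole has a positive Green's function. The heat equation argument of Theorem~\ref{thm:liouville} is not specific to the plane, but the strip coordinates are.

\subsection{Streamlines}
Theorems~\ref{thm:narrow} and~\ref{thm:corner} concern the sign of the stream function. They do not describe the topology of the streamlines, and in particular they do not count closed eddies.

\section{Appendix A}
In this appendix, we prove Lemma~\ref{lem:wall}. Let $\omega=\Delta u$. By translation, it suffices to consider $t=0$. Let $H=E(-2)^{1/2}/\ell(0)$. The interior estimates and~\eqref{eq:koebe} give
\begin{equation}\label{eq:crude}
|\omega|\le CE(-2)^{1/2}/d\le CH\delta^{-2},\qquad|t|\le1 .
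\end{equation}
This proves the lemma away from the walls. By symmetry, it remains to consider the wall $\eta=-\pi/2$.

We use the coordinates $(t,y)$, where $y=\eta+\pi/2$, and consider a point $\zeta_0=(0,y_0)$ with $y_0<1/2$ and $\omega(\zeta_0)<0$. Let $D$ be the triangle $\{0<y<1-|t|\}$, and let $\Gamma$ be the union of its two slanted sides, without the vertices on the wall. Let $\nu_0$ be the restriction to $\Gamma$ of the harmonic measure of $D$ at $\zeta_0$. We will show that
\begin{equation}\label{eq:goal}
\omega(\zeta_0)\ge-\int_\Gamma|\omega|\,d\nu_0 .
\end{equation}
This suffices. Indeed, the function
\[
\sum_\pm\frac{2(1\pm t)\,y}{((1\pm t)^2+y^2)^2}
\]
is positive and harmonic in $D$, is at least $1/(2y^2)$ on $\Gamma$, and is at most $4y_0$ at $\zeta_0$. Hence $\int_\Gamma y^{-2}\,d\nu_0\le8y_0$, and the lemma follows from~\eqref{eq:crude} and~\eqref{eq:goal}.

\emph{An auxiliary function.} Let $q\ge0$ be smooth and radial about $\zeta_0$, with $\int q\,dt\,dy=1$, and with support a small disc in $D\cap\{\omega<0\}$. Let $\phi\in H^1_0(D)$ satisfy $-\Delta_\zeta\phi=q$. Extending $\phi$ by zero, we have $\Delta_\zeta\phi=-q+\nu_0$ in $\Sigma$.

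For $\kappa>0$, let $v$ minimize
\[
\int_D\Big(\frac12|\nabla_\zeta v|^2+\big(|f'|^2\omega^+-\kappa q\big)v\Big)\,dt\,dy
\]
over the nonnegative functions in $H^1_0(D)$. A minimizer exists by coercivity and Fatou's lemma. This is an obstacle problem with locally bounded data. Hence (see~\cite{ks}) $v\in W^{2,r}_{\rm loc}(D)$ for all $r<\infty$, and $\Delta_\zeta v\le|f'|^2\omega^+-\kappa q$, with equality on $\{v>0\}$. On $\{v=0\}$, we have $\Delta_\zeta v=0$ almost everywhere.

Near the support of $q$, the function $v$ is superharmonic and not identically zero, so it is positive there. Therefore
\begin{equation}\label{eq:v}
\Delta_\zeta v=|f'|^2\omega^+1_{\{v>0\}}-\kappa q\quad\text{in }D .
\end{equation}
The maximum principle gives $0\le v\le\kappa\phi$. In particular, $v$ tends to zero on $\partial D$.

We claim that $v\le u$ if $\kappa$ is small. Since $u\ge0$ is strictly superharmonic where $\omega<0$, it is positive on the support of $q$. Thus $v\le\kappa\phi\le u$ there for small $\kappa$. On the open set $\{v>u\}$ we then have $q=0$ and $v>0$, so that $\Delta_\zeta(v-u)=|f'|^2\omega^-\ge0$. Since $v$ tends to zero on $\partial D$, this set is empty by the maximum principle.

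We now extend $v$ by zero to $\Sigma$. Both $v$ and $\kappa\phi-v$ are continuous and nonnegative, vanish outside $D$, and have Laplacians in $D$ that are bounded near each point of $\Gamma$. Hence the singular parts of their Laplacians on $\Gamma$ are nonnegative measures. Thus~\eqref{eq:v} holds in $\Sigma$ after the addition of a measure $\nu$ on $\Gamma$ with $0\le\nu\le\kappa\nu_0$.

\emph{Proof of~\eqref{eq:goal}.} We test $\Delta_\zeta v$ against $\chi_k\omega$. Since $\omega$ is harmonic, $\int q\omega\,dt\,dy=\omega(\zeta_0)$. Since $\omega\,\omega^+\ge0$, we get, for large $k$,
\[
-\kappa\,\omega(\zeta_0)-\kappa\int_\Gamma|\omega|\,d\nu_0\le\int v\,\big(2\nabla\chi_k\cdot\nabla\omega+\omega\Delta\chi_k\big)\,dA .
\]
Because $0\le v\le u$, the right-hand side is at most
\[
C\int_{D\cap\{\chi_k\ne1\}}d^{-2}u\,\big(d|\nabla\omega|+|\omega|\big)\,dA .
\]
By~\eqref{eq:int}, the integrand is integrable on $D$, so this bound tends to zero as $k\to\infty$. Dividing by $\kappa$, we obtain~\eqref{eq:goal}.\qed

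\end{document}
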